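\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\opn#1#2{\def#1{\operatorname{#2}}}
\opn\Spec{Spec} \opn\Ker{Ker} \opn\Coker{Coker} \opn\Pic{Pic} \opn\Aut{Aut}
\opn\GL{GL} \opn\SL{SL} \opn\Sp{Sp} \opn\SO{SO} \opn\CH{CH} \opn\ch{ch}
\opn\Sym{Sym} \opn\tr{tr} \opn\Inv{Inv}
\def\ZZ{{\mathbb Z}} \def\QQ{{\mathbb Q}} \def\AAA{{\mathbb A}}
\def\PP{{\mathbb P}} \def\EE{{\mathbb E}} \def\Gm{{\mathbb G}_m}
\def\Oo{{\mathcal O}} \def\Dd{{\mathcal D}} \def\Bb{{\mathcal B}}
\def\Kk{{\mathcal K}} \def\Ff{{\mathcal F}} \def\Hh{{\mathcal H}}
\def\k{{\bf k}} \def\KM{{\bf K}^M_2}
\def\disc#1{\langle #1\rangle}
\def\step#1{\medskip\noindent\underline{\bf\emph{Step #1.}}\ }
\let\phi=\varphi

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
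\newtheorem{example}[lemma]{Example}
\newtheorem{problem}[lemma]{Problem}

\begin{document}

\title{Principal bundles on affine cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group and $A$ a graded $\QQ$-algebra with
arbitrary singularities. We classify the $G$-torsors over $A$ that are
trivial over $A_0$. They correspond bijectively to tuples of
characteristic classes in $K_0(A,A_+)$, one for each degree of the Weyl
group. In particular, this determines the $\QQ$-algebras over which the
Bass--Quillen conjecture for $G$-torsors holds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{\emph{The problem}}
Vector bundles on an affine space are trivial \cite{Q,Su1}, and so are
vector bundles on a normal affine toric variety \cite{Gu1}. Gubeladze's
nilpotence theorem \cite{Gu2}, now known over all regular rings
\cite{CHWW2}, is the counterpart of the second result in higher
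$K$-theory. It concerns the stable group $\GL$, and \cite[\S1.3]{Gu2}
raises the question of what happens before stabilization.

The stable theory is now understood far beyond the toric case. In
characteristic 0, the group $K_0$ of every affine cone has been
expressed through differential forms \cite{CHWW1}. This paper is about
the bundles themselves, with any reductive structure group.

Let $A=A_0\oplus A_1\oplus\cdots$ be a graded ring and
$A_+=A_1\oplus A_2\oplus\cdots$. For a reductive group $G$ let
$H^1(A,A_+;G)$ be the set of isomorphism classes of \'etale $G$-torsors
over $A$ that become trivial over $A/A_+$. If $A_0$ is an algebraically
closed field, this is the set of all principal $G$-bundles on the cone
$\Spec A$.

\begin{problem}\label{problem}
Determine $H^1(A,A_+;G)$.
\end{problem}

The closest earlier results are the following.

\noindent$\bullet$ Let $A$ be a polynomial ring over a field of
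characteristic 0. The set is trivial if $G$ is \emph{totally isotropic},
that is, if the adjoint group has no anisotropic factor \cite{Ra}. It
can be nontrivial for anisotropic groups \cite{Pa}.

\noindent$\bullet$ For $A=R[t]$ with $R$ regular and $G$ totally
isotropic, triviality is the Bass--Quillen conjecture for torsors. See
\cite{Li} for $\GL_n$ and \cite{AHW} for general groups over a field,
and \cite{Liu} for unramified mixed characteristic.

\noindent$\bullet$ On smooth affine varieties, Nisnevich locally trivial
torsors can be studied by motivic obstruction theory \cite{Mo,AF,AHW}.
In the singular case, Fasel and Yakerson \cite{FY} classify the vector
bundles of rank $d$ on normal affine varieties of dimension $d=2,3$ over
algebraically closed fields by their Chern classes.

\noindent$\bullet$ For singular $A$ the group
$K_0(A,A_+)=\Ker(K_0(A)\to K_0(A_0))$ is often nonzero \cite{CHWW1}. So
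an answer to Problem \ref{problem} has to be a classification.

\subsection{\emph{Main result and its proof}}
Let $G$ be a split reductive group over $\QQ$ with maximal torus $T$ and
Weyl group $W$. The ring $\Inv(G)=\Sym(X^*(T)\otimes\QQ)^W$ is a
polynomial ring. Fix homogeneous generators $\kappa_1,\ldots,\kappa_r$
and let $d_1\le\cdots\le d_r$ be their degrees.

If $\QQ\subset A$, then $K_0(A,A_+)$ is a rational vector space
\cite{W}. It is the direct sum of the subspaces $K_0(A,A_+)^{(i)}$ on
which the Adams operation $\psi^c$ acts by $c^i$. A torsor
$P\in H^1(A,A_+;G)$ has characteristic classes
$\kappa_j(P)\in K_0(A,A_+)^{(d_j)}$, see Section \ref{classes}.

\begin{theorem}\label{main}
For every split reductive group $G$ and every graded $\QQ$-algebra $A$
the map
$$
\kappa=(\kappa_1,\ldots,\kappa_r):\ H^1(A,A_+;G)\longrightarrow
\bigoplus_{j=1}^rK_0(A,A_+)^{(d_j)}
$$
is bijective. Moreover, all these torsors are Zariski locally trivial.
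\end{theorem}

There is no condition on the dimension or the singularities of $A$, nor
on the type of $G$. For instance, an $E_8$-bundle on a complex cone
amounts to eight independent $K$-theory classes, of weights
$2,8,12,14,18,20,24,30$. Taking $A=R[t]$ and writing
$NK_0(R)=K_0(R[t],(t))$, we obtain

\begin{corollary}\label{BQ}
Let $R$ be a $\QQ$-algebra and $G$ a split reductive group. All
$G$-torsors over $R[t]$ that are trivial at $t=0$ are trivial if and
only if $NK_0(R)^{(d_j)}=0$ for $j=1,\ldots,r$.
\end{corollary}

The triviality criterion extends to nonsplit groups.

\begin{theorem}\label{isotropic}
Let $\k$ be a field of characteristic $0$, $G$ a totally isotropic
reductive $\k$-group, and $A$ a graded $\k$-algebra. A torsor
$P\in H^1(A,A_+;G)$ is trivial if and only if the characteristic classes
of $P\otimes_\k\bar\k$ vanish.
\end{theorem}

The proof of Theorem \ref{main} reduces to $A=R[t]$ and has two parts.

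In the first part we embed $\Spec R[t]$ in an affine space and henselize
along it. The result is regular, and we show that the variable $t$
contributes nothing to its torsion cohomology theories. Obstruction
theory on the henselization therefore sees only the rational homotopy
type of $BG$. This classifies the torsors that are induced from
Nisnevich locally trivial torsors on smooth varieties. We call such
torsors \emph{liftable}.

For $\SL_n$ and $\Sp_{2n}$ every torsor is liftable. For other groups,
liftability is a question about rational points over the function field
of the henselization, and obstruction theory does not address it. The
second part of the proof avoids this question. We cut $\Spec R[t]$ into
a smooth open set and a tube around a divisor, and argue by induction on
$\dim R$. The overlap of the two pieces is an algebraic version of the
nonarchimedean unit disc. We prove that it is also acyclic for torsion
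theories. It follows that the gluing data are controlled by $K_1$.

The acyclicity theorem uses Suslin's rigidity argument with relative
Picard groups \cite{Su2,Ga1}. Its form for Voevodsky's framed transfers
is due to Ananyevskiy and Druzhinin \cite{AD} for henselian local rings,
and to Druzhinin \cite{Dr} for smooth henselian pairs. Our pairs are
singular, and they require a different construction of the curve. The
rational homotopy type of $\SL_n$ was found by Asok, Fasel and Hopkins
\cite{AFH}. We extend their result to all split simply connected groups
by means of theorems of Bachmann and Yakerson \cite{BY,Ba}.

\subsection{\emph{Future directions}}
Three questions are left open.

\noindent$\bullet$ We prove nothing in characteristic $p$. The argument
extracts arbitrary roots of the power series $1-s$, and this is
impossible there.

\noindent$\bullet$ For nonsplit groups we obtain a criterion for
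triviality but no classification.

\noindent$\bullet$ In the spirit of \cite{Gu2}, one may ask whether the
higher unstable $K$-groups of $(A,A_+)$ modeled on $G$ are the sums
$\bigoplus_jK_p(A,A_+)^{(d_j)}$.

\subsection{Organization of the paper}
Section \ref{prelim} states the known results that we use. Section
\ref{rigid} proves the acyclicity theorem, and Section \ref{rational}
determines the rational type of $BG$. Liftable torsors are classified in
Section \ref{liftable}. Section \ref{gluing} shows that there are no
others. Theorems \ref{main} and \ref{isotropic} are deduced in Section
\ref{general}, and Section \ref{examples} makes them explicit for
several classes of cones.

\subsection{Conventions}
Rings are commutative $\QQ$-algebras, and ``smooth'' means smooth of
finite type over $\QQ$. Reductive groups are connected. A ring is
\emph{ind-smooth} if it is a filtered colimit of smooth rings. Functors
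on smooth rings are extended to ind-smooth rings by filtered colimits.
Cohomology of sheaves on smooth schemes is Nisnevich cohomology unless
stated otherwise.

\section{Discs, torsors, and motivic spectra}\label{prelim}

\subsection{\emph{Henselian discs}}\label{discs}
Let $(D,J)$ be a henselian pair. Then $(D,J')$ is henselian for every
ideal $J'\subset J$, and the following facts hold.
\begin{itemize}
\item[(H1)] $S(D)\to S(D/J)$ is onto for every smooth affine $D$-scheme
$S$ \cite{El}. In particular, isomorphisms between torsors under a
reductive group lift from $D/J$ to $D$.
\item[(H2)] $K_0(D)=K_0(D/J)$, and $K_1(D)\to K_1(D/J)$ is onto.
\item[(H3)] The \'etale cohomology of a torsion sheaf on a proper
$D$-scheme is unchanged by reduction modulo $J$ \cite[Corollary 1]{Ga2}.
\end{itemize}

\begin{definition}\label{base}
A \emph{base} is a triple $(\Lambda,I,\varpi)$, where $(\Lambda,I)$ is
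the henselization of a finitely generated algebra $B$ along an ideal
$\mathfrak a$, and one of the following holds:
\begin{itemize}
\item[(I)] $B$ is smooth and $\varpi=1$;
\item[(II)] $\mathfrak a=\varpi B$ for a non-zerodivisor $\varpi$, and
$B[1/\varpi]$ is smooth.
\end{itemize}
Let $\Lambda\disc t$ be the henselization of $\Lambda[t]$ along $I[t]$.
The \emph{disc} over the base is the ring
$\Dd=\Lambda\disc t[1/\varpi]$. We put $\Dd_0=\Lambda[1/\varpi]$.
\end{definition}

Each of $\Dd$ and $\Dd_0$ is a filtered colimit of \'etale algebras over
one smooth ring. The triple $(\Lambda\disc t,I\Lambda\disc t,\varpi)$ is
again a base of the same type. Henselization commutes with quotients, so
\begin{equation}\label{quotients}
\Lambda\disc t/(t^2-t)=\Lambda\times\Lambda,\qquad
\Lambda\disc t/I^N\Lambda\disc t=(\Lambda/I^N)[t].
\end{equation}
In particular, there are evaluations $\Dd\to\Dd_0$ at $t=0$ and $t=1$.
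For a functor $F$ with values in abelian groups, $\tilde F(\Dd)$ denotes
the kernel of the evaluation $F(\Dd)\to F(\Dd_0)$ at $t=0$. It is a
natural direct summand of $F(\Dd)$.

We will also use \emph{formal gluing} \cite[Tag 05E5]{SP}. If $R\to D$
is flat and $R/\varpi=D/\varpi$, then a module or an algebra over $R$ is
the same as a pair of such objects over $R[1/\varpi]$ and $D$, together
with an isomorphism over $D[1/\varpi]$.

\subsection{\emph{Characteristic classes}}\label{classes}
Let $G$ be split reductive. For a representation $V$ with weights $\mu$
put $\ch_i(V)=\sum\mu^i/i!$. These elements span the degree $i$ part of
$\Inv(G)$. A torsor $P$ on a smooth scheme $S$ defines a graded ring
homomorphism $\Inv(G)\to\CH^*(S)_\QQ$ that sends $\ch_i(V)$ to
$\ch_i(P_V)$, where $P_V$ is the associated vector bundle \cite{EG}. The
Chern character identifies $\CH^i(S)_\QQ$ with $K_0(S)_\QQ^{(i)}$.

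Every torsor $P$ over a ring $A$ is induced from a smooth affine scheme.
Indeed, choose $G\subset\GL_n$ and write the associated projective
module as a summand of $A^N$. Then $P$ is induced from
$\GL_N/(G\times\GL_{N-n})$. So we get a ring homomorphism
$$
\Inv(G)\to K_0(A)_\QQ,\qquad\ch_i(V)\mapsto[P_V]^{(i)}.
$$
The formula shows that it is independent of choices and natural in $A$.
By definition, $\kappa_j(P)$ is the image of $\kappa_j$.

Two systems of generators of $\Inv(G)$ are expressed through each other
by weighted homogeneous polynomials. Hence the validity of Theorem
\ref{main} does not depend on the choice of the $\kappa_j$.

\subsection{\emph{Torsors over smooth rings}}\label{smooth}
Let $\Bb$ be the motivic localization of the classifying space $BG$.

\begin{proposition}\label{known}
Let $G$ be split reductive and $U$ a smooth affine scheme.
\begin{itemize}
\item[(a)] Generically trivial torsors on $U$ are Zariski locally
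trivial.
\item[(b)] Nisnevich locally trivial torsors on $U\times\AAA^n$ are
extended from $U$. The space $\Bb(U)$ is the realization of the
simplicial groupoid of such torsors on $U\times\Delta^\bullet$.
\item[(c)] A torsor on $U\times\AAA^1$ that is trivial on $U\times0$ is
trivial.
\item[(d)] Let $G$ be simple and simply connected of rank $\ge2$, and
let $D$ be ind-smooth. An element of $G(D[x])$ with value $1$ at $x=0$
is a product of elements of root subgroups.
\end{itemize}
\end{proposition}

Part (a) is proved in \cite{CO}, part (b) in \cite{AHW}, and part (d) in
\cite{St}. The torsor in (c) is generically trivial by \cite{RR}, so (c)
follows from (a) and (b).

\begin{definition}
A torsor over a ring is \emph{liftable} if it is induced from a
Nisnevich locally trivial torsor on a smooth affine scheme.
\end{definition}

Call two isomorphisms of torsors \emph{homotopic} if they are joined by
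a chain of $\AAA^1$-homotopies. Proposition \ref{known}(b) gives the
following description of $\Bb(D)$ for an ind-smooth ring $D$. Its
components are the isomorphism classes of liftable torsors. The homotopy
classes of paths between two torsors are the homotopy classes of
isomorphisms between them.

\subsection{\emph{Motivic spectra}}\label{spectra}
A \emph{motivic spectrum} is a $\PP^1$-spectrum over $\QQ$. We write
$\EE^{p,q}$ for the cohomology theory represented by $\EE$, and
$\EE^0=\EE^{0,0}$. The hyperbolic form $h=1+\langle-1\rangle$ acts on
every motivic spectrum, and $h^2=2h$. The stable class of the self-map
$z\mapsto z^{2n}$ of $\AAA^1/\Gm$ is $nh$. On motivic cohomology $h$
acts as $2$.

For a strictly $\AAA^1$-invariant sheaf $M$ let $M_{-1}$ be its
contraction. Contraction is exact, and the Gersten resolution
\cite[Chapter 5]{Mo} shows that
\begin{equation}\label{gersten}
M_{-q}=0\quad\Longrightarrow\quad H^i(U,M)=0\ \text{ for $i\ge q$ and
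$U$ smooth.}
\end{equation}
A motivic $S^1$-spectrum is \emph{$q$-effective} if it lies in the
localizing subcategory generated by the objects
$\Gm^{\wedge q}\wedge U_+$. Let $f_q$ be the $q$-effective cover. We
need two theorems of Bachmann \cite[\S4]{Ba}, which complete the program
of \cite{BY}; see also \cite[Theorem 2.2.30]{ABH}.

\begin{proposition}\label{bachmann}
The following hold over a field of characteristic $0$.
\begin{itemize}
\item[(a)] For every strictly $\AAA^1$-invariant sheaf $M$ the sheaf
$\pi_0f_2M$ underlies a homotopy module. In particular, its cohomology
is represented by a $\PP^1$-spectrum.
\item[(b)] A bounded below $1$-effective $S^1$-spectrum is zero if its
$\PP^1$-stabilization is zero.
\end{itemize}
\end{proposition}

\section{Acyclicity of discs}\label{rigid}

\subsection{\emph{Transfers}}
Fix a motivic spectrum $\EE$, a smooth affine scheme $S$ whose tangent
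bundle is trivial of rank $d$, and a class $x\in\EE^0(S)$. Choose a
closed embedding $S\subset\AAA^K$ and a trivialization of its normal
bundle; this is possible for $K\gg0$.

Let $Y$ be a smooth affine scheme, $V=Y\times\AAA^1\times S$, and
$Z\subset V$ a closed subset, finite over $Y$. Homotopy purity gives a
map
\begin{align*}
\tr:\EE_Z^{2d+2,d+1}(V)&\cong\EE_Z^{2K+2,K+1}(Y\times\PP^{K+1})\\
&\to\EE^{2K+2,K+1}(Y_+\wedge\PP^{K+1}/\PP^K)=\EE^0(Y).
\end{align*}
It is natural in $Y$ and additive for disjoint unions. It is bijective
when $Z$ is a section over $Y$, because the complement of a section is
then a line bundle over $Y\times\PP^K$.

Let $C\subset V$ be given by equations $F_1=\cdots=F_d=0$, and let
$f\in\Oo(C)$. Suppose that $Z$ is open and closed in the zero set of $f$
and finite over $Y$. Extend $f$ to a function $\tilde f$ on a
neighborhood of $Z$ in $V$. Let $\vartheta$ be the tautological class of
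$\AAA^{d+1}$ with support at the origin, and put
$$
\langle f,Z\rangle=
\tr\bigl((F_1,\ldots,F_d,\tilde f)^*\vartheta\cup x\bigr)\in\EE^0(Y).
$$
A linear homotopy shows that the choice of $\tilde f$ does not matter.
This is Voevodsky's framed transfer, and the next lemma lists its usual
properties; compare \cite{AD}.

\begin{lemma}\label{transfer}
\begin{itemize}
\item[(a)] $\langle f,Z\sqcup Z'\rangle=
\langle f,Z\rangle+\langle f,Z'\rangle$.
\item[(b)] Let $\mathcal Z$ be open and closed in the zero set of
$(1-\lambda)f_0+\lambda f_1$ on $C\times\AAA^1$, and finite over
$Y\times\AAA^1$. Then
$\langle f_0,\mathcal Z_0\rangle=\langle f_1,\mathcal Z_1\rangle$.
\item[(c)] If $nh\cdot x=0$ and $f=v\ell^{2n}$ near $Z$, where $v$ is a
unit, then $\langle f,Z\rangle=0$.
\item[(d)] Let $Z$ be the image of a section $\tau:Y\to C$, and let $f$
generate its ideal near $Z$. Then $\langle f,Z\rangle=0$ if and only if
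$\tau^*x=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from the additivity and naturality of $\tr$ and
from homotopy invariance. In (c), extend $v$ and $\ell$ to a
neighborhood of $Z$ in $V$. The class under the trace sign is then
$(F_1,\ldots,F_d,\ell)^*\vartheta\cup\langle v\rangle nh\cdot x=0$. In
(d), that class corresponds to $\tau^*x$ under the purity isomorphism
for $Z\subset V$, and $\tr$ is bijective.
\end{proof}

All the data involved are finitely presented. So the construction and
the lemma extend to the case when $\Oo(Y)$ is ind-smooth.

\subsection{\emph{Rigidity}}
We begin with a form of the implicit function theorem.

\begin{lemma}\label{implicit}
Let $(D,J)$ be a henselian pair and $\varpi\in D$ a non-zerodivisor. Let
$U\to\AAA^q$ be an \'etale morphism of affine schemes, and let
$w\in U(D[1/\varpi])$ lie over $c^0$. Then there is an integer $N$ with
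the following property. Every point $c$ congruent to $c^0$ modulo
$\varpi^{2N}J$ lifts to a point of $U(D[1/\varpi])$ congruent to $w$
modulo $J[1/\varpi]$.
\end{lemma}

\begin{proof}
Present $U$ over $\AAA^q$ by as many equations as variables $y$, with
invertible Jacobian \cite[Tag 00U9]{SP}. Move $w$ to the origin and
multiply the equations by the inverse of the Jacobian matrix at $w$.
They take the form
$$
y+(\text{terms linear in }c)+(\text{terms of degree}\ge2)=0.
$$
Substitute $y=\varpi^Ny'$ and $c=\varpi^{2N}c'$, and divide by
$\varpi^N$. For $N\gg0$ the resulting system has coefficients in $D$. If
$c'\equiv0\pmod J$, then $y'=0$ is a solution modulo $J$ whose Jacobian
matrix is the identity modulo $J$. It lifts to $D$.
\end{proof}

\begin{theorem}\label{rigidity}
Let $\Dd$ be the disc over a base $(\Lambda,I,\varpi)$, $S$ a smooth
affine scheme, and $\phi\in S(\Dd)$ a point with values
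$\phi_0,\phi_1\in S(\Dd_0)$ at $t=0,1$. Let $x\in\EE^0(S)$ satisfy
$nh\cdot x=0$ for some $n\ge1$. If $\phi_0^*x=0$, then $\phi_1^*x=0$.
\end{theorem}

\begin{proof}
Replace $S$ by the total space of a vector bundle complementary to its
tangent bundle, and compose $\phi$ with the zero section. So we can
assume that the tangent bundle of $S$ is trivial of rank $d$. Put
$$
D=\Lambda\disc t,\qquad X=\Spec\Lambda/I,\qquad Y=\Spec\Dd_0,\qquad m=2n.
$$

\step1 \emph{The curve.} Choose a finite morphism
$p=(p_1,\ldots,p_d):S\to\AAA^d$ and generators $s_1,\ldots,s_k$ of
$\Oo(S)$ as a $\QQ[p]$-module. The conormal module of the graph of
$\phi$ is $\phi^*\Omega_S$, which is free. Choose elements
$Q_1,\ldots,Q_d$ of the ideal of the graph in $\Dd\otimes\Oo(S)$ that
give a basis of this module. They are $\Dd$-linear combinations of
finitely many functions on $S$. Express multiplication by these
functions on $s_1,\ldots,s_k$ by matrices over $\QQ[p]$. Let $e\ge2$
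exceed the degrees of all the entries, and write
$$
(p_j-\phi^*p_j)^e+Q_j=p_j^e+\sum_lc^0_{jl}b_l,\qquad c^0_{jl}\in\Dd.
$$
Here $b_l$ runs through the functions just mentioned and the powers
$p_i^a$ with $a<e$.

Regard the coefficients as indeterminates $c=(c_{jl})\in\AAA^q$. The
equations
$$
F_j=p_j^e+\sum_lc_{jl}b_l=0,\qquad j=1,\ldots,d,
$$
define a subscheme $\mathcal C\subset\AAA^q\times S$. By induction on
the degree in $p$, the ring $\Oo(\mathcal C)$ is spanned over $\QQ[c]$
by the products $p^\alpha s_i$ with all $\alpha_j<e$. So $\mathcal C$ is
finite over $\AAA^q$. Being a relative complete intersection, it is also
flat. It is \'etale over $\AAA^q$ at the $\Dd$-point $(c^0,\phi)$,
because $e\ge2$.

Apply Lemma \ref{implicit} to the open subset of $\mathcal C$ where the
Jacobian of the $F_j$ is invertible, with $J=(t^2-t)ID$. By
(\ref{quotients}) we have $\Dd=\Dd_0[t]+\varpi^{2N}J$ for both types of
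bases. So we can take the coefficients $c_{jl}$ in $\Dd_0[t]$. For this
choice, the equations $F_j=0$ define a scheme
$C\subset Y\times\AAA^1\times S$ that is finite and flat over
$\AAA^1_Y$. It has a section over $\Dd$ along which it is \'etale. Hence
$$
\Oo(C)\otimes_{\Dd_0[t]}\Dd=\Dd\times\Oo'.
$$
At $t=0$ and $t=1$ this section projects to $\phi_0$ and $\phi_1$.

\step2 \emph{The model.} For a base of type (I) put $C^\circ=C$. For a
base of type (II) choose a finite $D$-subalgebra $\Oo''\subset\Oo'$ with
$\Oo''[1/\varpi]=\Oo'$, and glue $\Oo(C)$ formally with $D\times\Oo''$.
In both cases we get a finite $\AAA^1_\Lambda$-scheme $C^\circ$ without
$\varpi$-torsion such that $C^\circ[1/\varpi]=C$, and such that
$\Spec D$ is open and closed in $C^\circ\otimes_{\Lambda[t]}D$. By
(\ref{quotients}) this gives decompositions
$$
C^\circ_X=\AAA^1_X\sqcup C',\qquad
C^\circ|_{t=i}=\tau_i\sqcup\Delta_i\quad(i=0,1).
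$$
Here $\tau_i$ is a section over $\Lambda$, its reduction is the point
$t=i$ of $\AAA^1_X$, and $(\Delta_i)_X\subset C'$. Each $\tau_i$ is a
Cartier divisor with local equation $t-i$.

By Zariski's main theorem, $C^\circ$ is the preimage of $\AAA^1_\Lambda$
in a finite $\PP^1_\Lambda$-scheme $\bar C$. Let $C_\infty$ be the fiber
of $\bar C$ at infinity and $\Delta=C_\infty\sqcup\Delta_1$. Denote by
$\Pic(\bar C,\Delta)$ the group of line bundles on $\bar C$ with a
trivialization along $\Delta$. A Cartier divisor disjoint from $\Delta$
defines an element of this group.

\step3 \emph{The root.} We prove the following

\medskip\noindent{\bf\em Claim.} There is an element
$L\in\Pic(\bar C,\Delta)$ such that $L^m=\Oo(\tau_1-\tau_0)$ and the
underlying line bundle of $L$ is trivial on $C^\circ_X$.

\medskip
We first work over $X$. Let $s=1/t$, and let $\epsilon$ be the
idempotent on $C^\circ_X$ that equals $1$ on $\AAA^1_X$ and $0$ on $C'$.
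For some $a$ the function $s^a\epsilon$ extends regularly over the fiber
at infinity. Let $g\in\QQ[s]$ be the Taylor polynomial of degree $a$ of
$(1-s)^{1/m}$, and put $\rho=g^m/(1-s)$. Then
$\rho\equiv1\pmod{s^{a+1}}$. Therefore the function
$$
w=1+\frac{\rho-1}{s^a}\cdot s^a\epsilon,
$$
which equals $\rho$ on $\AAA^1_X$ and $1$ on $C'$, is regular near
infinity and equals $1$ on $\Delta_X$.

Let $\Theta$ be the divisor of $g(1/t)$ on $\AAA^1_X$. Its support is
finite over $X$. So it is a Cartier divisor on $\bar C_X$, disjoint from
$\Delta_X$ and principal on $C^\circ_X$. The divisor of $w$ is
$m\Theta-(\tau_1-\tau_0)$. Hence
$$
\Oo(\Theta)^m=\Oo(\tau_1-\tau_0)\quad\text{in }\Pic(\bar C_X,\Delta_X).
$$

Now let $j:\bar C\setminus\Delta\to\bar C$ be the inclusion. The Kummer
sequence for the sheaf of units that equal $1$ on $\Delta$ gives an
exact sequence
$$
H^1_{\text{\'et}}(\bar C,j_!\mu_m)\to\Pic(\bar C,\Delta)
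\xrightarrow{m}\Pic(\bar C,\Delta)\to H^2_{\text{\'et}}(\bar C,j_!\mu_m).
$$
There is a similar sequence over $X$, and by (H3) the outer terms of the
two sequences agree. It follows that $\Oo(\tau_1-\tau_0)=L_1^m$ for some
$L_1$. The restriction of $L_1$ to $\bar C_X$ differs from $\Oo(\Theta)$
by an $m$-torsion element, and this element lifts to an $m$-torsion
element of $\Pic(\bar C,\Delta)$. Correcting $L_1$ by the lift proves
the Claim.

\step4 \emph{The relation.} If $Z\subset C^\circ$ is closed and finite
over $\Lambda$, then $I\Oo(Z)$ lies in the Jacobson radical of $\Oo(Z)$.
So $L$ is trivial on $Z$, and hence on a neighborhood of $Z$. This
applies to $Z=\tau_0$.

By Serre vanishing, for $b\gg0$ there is a section $\ell$ of
$L\otimes\Oo_{\PP^1}(b)$ such that
$$
\ell/t^b=1\ \text{on }C_\infty,\qquad\ell=1\ \text{on }\Delta_1,\qquad
\ell\ \text{vanishes nowhere on }\tau_0.
$$
Its zero set $Z$ is closed in $\bar C$ and contained in $C^\circ$, so it
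is finite over $\Lambda$. Since $L^m=\Oo(\tau_1-\tau_0)$, both
$$
f_0=(t-1)\ell^m\qquad\text{and}\qquad f_1=(t-1)(t-2)^{mb}
$$
are regular functions on $C^\circ$. The zero set of $f_0$ is
$\tau_0\sqcup Z\sqcup\Delta_1$. Near $\tau_0$ the function $f_0$
generates the ideal of $\tau_0$, and near $Z$ it is a unit times an
$m$th power. The function $f_1$ has the same properties, with $\tau_1$
in place of $\tau_0$ and $Z'=\{t=2\}$ in place of $Z$.

Put $f_\lambda=(1-\lambda)f_0+\lambda f_1$. We have
$f_\lambda/t^{mb+1}=1$ on $C_\infty\times\AAA^1$. So the zero set of
$f_\lambda$ is proper, and hence finite, over $\Lambda[\lambda]$. Near
$\Delta_1\times\AAA^1$ the function $f_\lambda$ is the product of $t-1$
and a function that equals $1$ on $\Delta_1\times\AAA^1$; here we use
that $m$ is even. So $\Delta_1\times\AAA^1$ is open and closed in the
zero set. Remove it and invert $\varpi$. By Lemma \ref{transfer}(a,b),
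$$
\langle f_0,\tau_0\rangle+\langle f_0,Z\rangle=
\langle f_1,\tau_1\rangle+\langle f_1,Z'\rangle.
$$
The second term on each side is zero by Lemma \ref{transfer}(c). Since
$\tau_i^*x=\phi_i^*x$, the theorem follows from Lemma \ref{transfer}(d).
\end{proof}

\subsection{\emph{Consequences}}
In this subsection $\Dd$ is the disc over an arbitrary base.

\begin{corollary}\label{divisible}
For every motivic spectrum $\EE$ and every $n\ge1$, multiplication by
$nh$ is bijective on $\tilde\EE^{p,q}(\Dd)$. In particular, the groups
$\tilde H^p(\Dd,\ZZ(q))$ are rational vector spaces.
\end{corollary}

\begin{proof}
We can assume that $p=q=0$. Let $y\in\tilde\EE^0(\Dd)$ be killed by
$nh$. Write $y=\psi^*x$, where $S$ is smooth and affine,
$\psi\in S(\Dd)$, and $x\in\EE^0(S)$ is killed by $nh$. The substitution
$t\mapsto tt'$ extends to a homomorphism
$\Lambda\disc t\to\Lambda\disc t\disc{t'}$. It turns $\psi$ into a point
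$\phi$ of $S$ over the disc with base $\Lambda\disc t$. We have
$\phi_1=\psi$, and $\phi_0^*x=0$ because $y$ vanishes at $t=0$. So $y=0$
by Theorem \ref{rigidity}.

Thus $nh$ is injective for all $\EE$ and all $n$. The cohomology groups
of the cone $\EE/nh$ are killed by $(nh)^2=2n^2h$. Hence their reduced
parts vanish on $\Dd$, and $nh$ is bijective.
\end{proof}

Call a strictly $\AAA^1$-invariant sheaf $M$ \emph{negligible} if
$M\otimes\QQ$ vanishes on smooth schemes over $\QQ(\sqrt{-1})$.

\begin{corollary}\label{negligible}
If $M$ is negligible, then $\tilde H^i(\Dd,M)=0$ for $i\ge2$.
\end{corollary}

\begin{proof}
Put $M'=\pi_0f_2M$. The map $M'\to M$ becomes an isomorphism after two
contractions. By (\ref{gersten}) its kernel and cokernel have no
cohomology in degrees $\ge2$. So
$\tilde H^i(\Dd,M')\to\tilde H^i(\Dd,M)$ is onto for $i\ge2$.

The functor $f_2$ commutes with colimits and with \'etale base change,
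so $M'$ is negligible. By Proposition \ref{bachmann}(a) its cohomology
is represented by a motivic spectrum. Restriction to $\QQ(\sqrt{-1})$
followed by the transfer is multiplication by the trace form
$\langle2,-2\rangle=h$. Hence every element of $H^i(\Dd,M')$ is killed
by some $nh$, and Corollary \ref{divisible} gives
$\tilde H^i(\Dd,M')=0$.
\end{proof}

\section{The rational type of $BG$}\label{rational}

In Sections \ref{rational}--\ref{gluing} the group $G$ is split, simple,
and simply connected. Then $d_1=2<d_2$, and the degree $3$ occurs only
in type $A$. The space $\Bb$ is simply connected, and
$\pi_2\Bb=\pi_1^{\AAA^1}G$. By \cite[Theorem 1]{MS} this sheaf is $\KM$
if $G$ is not symplectic, and ${\bf K}^{MW}_2$ otherwise. In both cases
it maps onto $\KM$.

\begin{lemma}\label{effective}
The $S^1$-spectrum $\Sigma^\infty\Bb$ is $1$-effective.
\end{lemma}

\begin{proof}
The cofiber of a dense open immersion of smooth schemes is
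$1$-effective: stratify the complement and apply homotopy purity. The
big cell of $G$ is open in an affine space, so $\Sigma^\infty G$ is
$1$-effective. The bar construction builds $\Sigma^\infty\Bb$ from the
spectra $\Sigma^\infty(\Sigma G)^{\wedge i}$ with $i\ge1$.
\end{proof}

The fiber of the map of $S^1$-spectra $\ZZ(2)[4]\to\KM[2]$ has homotopy
sheaves $\Hh^i(\ZZ(2))$ with $i\le1$, and
\begin{equation}\label{contract}
\Hh^i(\ZZ(2))_{-1}=\Hh^{i-1}(\ZZ(1))=0\qquad(i\le1).
\end{equation}
So this fiber admits no nonzero maps from $1$-effective spectra. By
Lemma \ref{effective}, the composite
$\Bb\to K(\pi_2\Bb,2)\to K(\KM,2)$ lifts to a class
$u_1\in H^4(\Bb,\ZZ(2))$. This class is rationally nonzero because it
induces an epimorphism on $\pi_2$.

Choose representations $V_j$ such that the elements
$\kappa_j=\ch_{d_j}(V_j)$ generate $\Inv(G)$. For $j\ge2$ let
$u_j\in H^{2d_j}(\Bb,\ZZ(d_j))$ be the $d_j$th Newton polynomial in the
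Chern classes of $V_j$. The rational Chow ring of $\Bb$ is $\Inv(G)$; we
recall this in the next proof. So each $u_j$, including $u_1$, is
rationally a nonzero multiple of $\ch_{d_j}(V_j)$. Let $\Ff$ be the
fiber of
$$
u=(u_1,\ldots,u_r):\Bb\to\Kk=\prod_{j=1}^rK(\ZZ(d_j),2d_j).
$$

\begin{proposition}\label{fiber}
The space $\Ff$ is simply connected and its homotopy sheaves are
negligible. If $G$ is not $\SL_n$ or $\Sp_{2n}$, then
$(\pi_2\Ff)_{-1}=0$.
\end{proposition}

\begin{proof}
The space $K(\ZZ(d),2d)$ is $(d-1)$-connected. So $\pi_2\Kk=\KM$, the
map $\pi_2u$ is onto, and $\Ff$ is simply connected. If $G$ is not
$\SL_n$ or $\Sp_{2n}$, then $\pi_2u$ is an isomorphism and $d_2\ge4$. In
this case $\pi_2\Ff$ is a quotient of $\pi_3\Kk=\Hh^1(\ZZ(2))$, and
(\ref{contract}) applies.

It remains to show that $u$ induces isomorphisms on $\pi_*\otimes\QQ$
over $\QQ(\sqrt{-1})$. We now work over this field. Rational
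$\PP^1$-spectra are then the same as rational motives
\cite[\S16.2]{CD}.

By \cite{AFH}, for $d\ge2$ the fundamental class
$\AAA^d\setminus0\to K(\ZZ(d),2d-1)$ is a rational equivalence. The bar
construction therefore filters $\Sigma^\infty K(\ZZ(d),2d)\otimes\QQ$
with quotients $\Sigma^\infty(\PP^1)^{\wedge di}\otimes\QQ$, $i\ge1$. So
this spectrum is $1$-effective. Its motive is
$\bigoplus_{i\ge1}\QQ(di)[2di]$, since there are no maps from a Tate
motive to shifts of Tate motives of lower weight. The powers of the
tautological class are nonzero, as one sees on projective spaces. Thus
$\Sigma^\infty\Kk\otimes\QQ$ is $1$-effective, the motive of $\Kk$ is a
sum of motives $\QQ(i)[2i]$, and the rational Chow ring of $\Kk$ is the
polynomial ring on the $r$ tautological classes.

Rational motives satisfy \'etale descent, so $\Bb$ has the motive of the
geometric classifying space of $G$. This motive is a direct summand of
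that of $BT$. Indeed, up to homotopy $BT\to BG$ is a smooth projective
fibration in flag varieties, and $\CH^*(BT)$ contains a class of nonzero
degree on the fibers. So the motive of $\Bb$ is also a sum of motives
$\QQ(i)[2i]$, with finitely many summands for each $i$. Its Chow ring is
$\Inv(G)$ by \cite{EG}.

By the choice of the $V_j$, the map $u$ induces an isomorphism of
rational Chow rings, and hence of rational motives. The cofiber of
$\Sigma^\infty u\otimes\QQ$ is connective and $1$-effective, so it is
zero by Proposition \ref{bachmann}(b). In other words, $u$ induces an
isomorphism on rational $\AAA^1$-homology. Both spaces are simply
connected, so $u$ induces isomorphisms on $\pi_*\otimes\QQ$
\cite[\S4]{AFH}.
\end{proof}

\section{Liftable torsors}\label{liftable}

\subsection{\emph{Torsors on a disc}}
Let $\Dd$ be the disc over a base. A liftable torsor $P$ over $\Dd$ has
classes $u_j(P)\in\CH^{d_j}(\Dd)$. An automorphism $a$ of $P$ is a loop
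in $\Bb(\Dd)$, so it has classes
$u_j(a)\in H^{2d_j-1}(\Dd,\ZZ(d_j))$. These are additive in $a$ and
natural for homomorphisms of ind-smooth rings. They are invariant under
conjugation by isomorphisms of torsors, because $\Kk$ is an $H$-space.

A \emph{framing} of a torsor is a trivialization at $t=0$. An
isomorphism $\theta$ between framed torsors has a value
$\theta(0)\in G(\Dd_0)$. We call $\theta$ \emph{based} if $\theta(0)$ is
homotopic to $1$.

\begin{proposition}\label{ondisc}
Let $P$ and $P'$ be framed liftable torsors over $\Dd$.
\begin{itemize}
\item[(a)] Every element of $\bigoplus_j\widetilde\CH{}^{d_j}(\Dd)$ is
the value of $u$ on a framed liftable torsor.
\item[(b)] If $u(P)=u(P')$, then there is a based isomorphism $P\to P'$.
\item[(c)] Every element of $\bigoplus_j\tilde H^{2d_j-1}(\Dd,\ZZ(d_j))$
equals $u(a)$ for a based automorphism $a$ of $P$.
\item[(d)] Assume that $G$ is not $\SL_n$ or $\Sp_{2n}$. A based element
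$\gamma\in G(\Dd)$ with $u(\gamma)=0$ is homotopic to $1$.
\end{itemize}
\end{proposition}

\begin{proof}
For a pointed motivic space $\mathcal Y$ let $N\mathcal Y$ be the fiber
of $\mathcal Y(\Dd)\to\mathcal Y(\Dd_0)$ over the base point. The
functor $N$ preserves fiber sequences, and
$$
\pi_kNK(M,i)=\tilde H^{i-k}(\Dd,M),\qquad
\pi_kN\Kk=\bigoplus_j\tilde H^{2d_j-k}(\Dd,\ZZ(d_j)).
$$
Since $\Kk$ and $\Ff$ are simply connected, the Moore--Postnikov tower
of $u$ consists of principal fibrations
$$
\Bb_i\to\Bb_{i-1}\to K(\pi_i\Ff,i+1),\qquad i\ge2,\quad\Bb_1=\Kk;
$$
see \cite[Appendix B]{Mo} and \cite[\S6]{AF}. By Corollary
\ref{negligible} and Proposition \ref{fiber}, the groups
$\tilde H^{i+1}(\Dd,\pi_i\Ff)$ and $\tilde H^i(\Dd,\pi_i\Ff)$ vanish. So
all fibers of $N\Bb_i\to N\Bb_{i-1}$ are nonempty and connected.

Under the assumption of (d) we also have
$\tilde H^{i-1}(\Dd,\pi_i\Ff)=0$. For $i\ge3$ the reason is the same,
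and for $i=2$ it follows from (\ref{gersten}) and the equality
$(\pi_2\Ff)_{-1}=0$. In this case the fibers are simply connected.

The rings $\Dd$ and $\Dd_0$ are filtered colimits of smooth rings of
bounded dimension, and dimension bounds the Nisnevich cohomological
dimension. So the connectivity of $N\Bb\to N\Bb_i$ tends to infinity
with $i$. We conclude that $N\Bb\to N\Kk$ is bijective on $\pi_0$ and
surjective on $\pi_1$ at every base point. Under the assumption of (d)
it is also injective on $\pi_1$.

By Section \ref{smooth}, every component of $N\Bb$ contains a framed
liftable torsor. A path in $N\Bb$ between two such torsors yields a
based isomorphism, and every based isomorphism arises from such a path.
This gives (a)--(d).
\end{proof}

\subsection{\emph{Polynomial rings}}\label{polynomial}
Put $NH^1(R,G)=H^1(R[t],(t);G)$.

Let $R$ be a finitely generated algebra. Write it as a quotient of a
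polynomial ring, and let $\Lambda$ be the henselization of that
polynomial ring along the kernel. This is a base of type (I). Both
$\Lambda\to R$ and $\Dd=\Lambda\disc t\to R[t]$ are surjections with
henselian kernel. By (H2), the Chern character, and Corollary
\ref{divisible},
\begin{equation}\label{chow}
\widetilde\CH{}^i(\Dd)\cong\tilde K_0(\Dd)_\QQ^{(i)}\cong NK_0(R)^{(i)}.
\end{equation}
For a framed liftable torsor $P$ over $\Dd$, this isomorphism sends
$u_j(P)$ to $q_j\kappa_j(P\otimes_\Dd R[t])$, where $q_j\in\QQ^\times$
does not depend on $P$.

\begin{proposition}\label{liftclass}
For $R$ finitely generated, $\kappa$ maps the set of liftable elements
of $NH^1(R,G)$ bijectively onto $\bigoplus_jNK_0(R)^{(d_j)}$.
\end{proposition}

\begin{proof}
By (H1), a morphism from $\Spec R[t]$ to a smooth affine scheme extends
to $\Spec\Dd$. So a liftable torsor over $R[t]$ extends to a liftable
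torsor over $\Dd$. A trivialization at $t=0$ extends as well. Now apply
(\ref{chow}) and Proposition \ref{ondisc}(a,b).
\end{proof}

\section{Every torsor is liftable}\label{gluing}

\begin{theorem}\label{all}
Let $R$ be a finitely generated algebra. Then
$\kappa:NH^1(R,G)\to\bigoplus_jNK_0(R)^{(d_j)}$ is bijective, and every
element of $NH^1(R,G)$ is liftable.
\end{theorem}

\begin{proof}
Torsors under $\SL_n$ and $\Sp_{2n}$ are Zariski locally trivial on any
scheme. They are therefore liftable by Section \ref{classes}, and
Proposition \ref{liftclass} applies. Assume that $G$ is any other group.
Its rank is then at least $2$.

By Proposition \ref{liftclass}, both assertions will follow if we show
that $\kappa$ is injective. We use induction on $\dim R$. Let $P$ and
$P'$ be torsors over $R[t]$, framed at $t=0$, with
$\kappa(P)=\kappa(P')$. All their characteristic classes agree, and
$NK_0(R)$ is torsion free. Hence
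\begin{equation}\label{sameK}
[P_V]=[P'_V]\in K_0(R[t])\quad\text{for every representation }V.
\end{equation}

\step1 \emph{The two pieces.} By (H1) we can assume that $R$ is reduced.
By Proposition \ref{known}(c) we can assume that it is not smooth; this
also settles the case of dimension $0$. Choose a non-zerodivisor
$\varpi\in R$ such that $R'=R[1/\varpi]$ is smooth. By Proposition
\ref{known}(c) there are trivializations
$$
e:G\to P,\qquad e':G\to P'\qquad\text{over }R'[t].
$$
We normalize them so that they agree with the framings at $t=0$.

Let $\Lambda$ be the henselization of $R$ along $\varpi$. This is a base
of type (II). Put $D=\Lambda\disc t$ and $\Dd=D[1/\varpi]$. Formal
gluing applies to the square
\begin{equation}\label{square}
\begin{matrix}
R[t]&\longrightarrow&D\\
\downarrow&&\downarrow\\
R'[t]&\longrightarrow&\Dd.
\end{matrix}
\end{equation}

\step2 \emph{An isomorphism over $D$.} Write $R$ as a quotient of a
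polynomial ring $B$. Let $\Lambda^\sharp$ be the henselization of $B$
along the kernel of $B\to R/\varpi$, and let
$\Dd^\sharp=\Lambda^\sharp\disc t$ be the corresponding disc of type
(I). We have surjections with henselian kernels
$$
\Dd^\sharp\to D\to(R/\varpi)[t].
$$
By the induction hypothesis, $P$ and $P'$ are liftable modulo $\varpi$.
By (H1) their reductions extend to liftable torsors $P^\sharp$ and
$P'^\sharp$ over $\Dd^\sharp$. Applying (H1) twice more, we identify the
restrictions of these torsors to $D$ with $P_D$ and $P'_D$, and we lift
the framings to $\Lambda^\sharp$.

By (\ref{chow}) for the ring $R/\varpi$ we have
$u(P^\sharp)=u(P'^\sharp)$. Proposition \ref{ondisc}(b) gives a based
isomorphism $\theta:P^\sharp\to P'^\sharp$. We keep the letter $\theta$
for the induced isomorphisms over $D$ and $\Dd$, and put
$$
\gamma=e'^{-1}\theta e\in G(\Dd).
$$
This element is based. It measures the failure of $\theta$ and
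$e'e^{-1}$ to agree on the overlap.

\step3 \emph{Killing the classes of $\gamma$.} The square (\ref{square})
has a Mayer--Vietoris sequence \cite[\S7]{TT}
$$
K_1(D)\oplus K_1(R'[t])\to K_1(\Dd)\xrightarrow{\partial}K_0(R[t]).
$$
Let $y_j\in K_1(\Dd)$ be the class of $\gamma$ acting on $V_j$. It lies
in $\tilde K_1(\Dd)$ because $\gamma$ is based. We have
$\partial y_j=\pm([P_{V_j}]-[P'_{V_j}])$, and this is zero by
(\ref{sameK}). Furthermore, $K_1(R'[t])=K_1(R')$, and
$K_1(\Dd^\sharp)\to K_1(D)$ is onto by (H2). Subtracting the values at
$t=0$, we see that $y_j$ comes from $\tilde K_1(\Dd^\sharp)$.

Rationally, $u_j(\gamma)$ is a multiple of the Chern character
$\ch_{d_j}(y_j)$. By Corollary \ref{divisible} the reduced motivic
cohomology groups of both discs are rational vector spaces. Hence
$u_j(\gamma)$ is the image of an element
$$
z_j\in\tilde H^{2d_j-1}(\Dd^\sharp,\ZZ(d_j)).
$$
By Proposition \ref{ondisc}(c) for $\Dd^\sharp$, there is a based
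automorphism $a$ of $P^\sharp$ with $u_j(a)=-z_j$ for all $j$. Replace
$\theta$ by $\theta a$. This replaces $\gamma$ by
$\gamma\cdot e^{-1}ae$. The new element $\gamma$ is based and satisfies
$u(\gamma)=0$.

By Proposition \ref{ondisc}(d) for $\Dd$, the element $\gamma$ is
homotopic to $1$. By Proposition \ref{known}(d) it is a product of
elements of root subgroups.

\step4 \emph{Approximation.} Give $\Dd$ the ring topology in which the
subgroups $\varpi^ND$ form a basis of neighborhoods of zero. The image
of $R'[t]$ is dense by (\ref{quotients}). So the closure of the image of
$G(R'[t])$ in the topological group $G(\Dd)$ contains the root
subgroups, and hence it contains $\gamma$.

By means of $e$, the group $\Aut(P_D)$ is a subgroup of $G(\Dd)$. We
claim that it is open. The automorphism scheme of $P_D$ is affine and of
finite type over $D$. Choose generators of its coordinate ring that
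vanish at the identity. They are continuous functions on $G(\Dd)$, so
they take values in $D$ on a neighborhood of $1$. This proves the claim.

Consequently $\gamma=\beta\delta$, where $\beta$ comes from $G(R'[t])$
and $e\delta e^{-1}\in\Aut(P_D)$. The isomorphisms
$$
\theta\circ(e\delta e^{-1})^{-1}\ \text{ over }D\qquad\text{and}\qquad
e'\beta e^{-1}\ \text{ over }R'[t]
$$
agree over $\Dd$. They glue to an isomorphism $P\cong P'$.
\end{proof}

\section{Reductive groups and graded algebras}\label{general}

\subsection{\emph{Proof of Theorem \ref{main}}}
Now $G$ is an arbitrary split reductive group.

\step1 Let $A=R[t]$. Both sides of the map $\kappa$ commute with
filtered colimits, so we can assume that $R$ is finitely generated. We
show that $\kappa$ is bijective and that all elements of $NH^1(R,G)$ are
liftable.

For $G=\Gm$ this follows from (\ref{chow}) with $i=1$, since
$\Pic(\Dd)=\Pic(R[t])$. For simple simply connected groups it is Theorem
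\ref{all}. Both assertions pass to products. In general there is a
central isogeny $G'\to G$, where $G'$ is such a product. Let $\mu$ be
its kernel.

We claim that $NH^1(R,G')\to NH^1(R,G)$ is onto. The obstruction to
lifting $P$ to $G'$ lies in $H^2_{\text{\'et}}(R[t],\mu)$. In
characteristic $0$ this group equals $H^2_{\text{\'et}}(R,\mu)$. The
obstruction vanishes at $t=0$, so a lift $P'$ exists. The torsor
$P'|_{t=0}$ is induced from a $\mu$-torsor over $R$. Twisting $P'$ by
the inverse of this $\mu$-torsor makes it trivial at $t=0$, which proves
the claim.

We have $\Inv(G')=\Inv(G)$, and the composite
$$
NH^1(R,G')\to NH^1(R,G)\xrightarrow{\kappa}\bigoplus_jNK_0(R)^{(d_j)}
$$
is bijective. Since the first map is onto, both maps are bijective. The
first map also preserves liftability.

\step2 Let $A$ be any graded algebra. We use the Swan--Weibel homotopy
$\nu:A\to A[t]$, $\sum a_i\mapsto\sum a_it^i$. If
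$P\in H^1(A,A_+;G)$, then $\nu_*P\in NH^1(A,G)$, and $P$ is the value of
$\nu_*P$ at $t=1$. So $\kappa$ is injective by Step 1. It also follows
that $P$ is liftable. By Proposition \ref{known}(a) it is therefore
Zariski locally trivial.

Let $y\in\bigoplus_jK_0(A,A_+)^{(d_j)}$. By Step 1 there is a torsor
$Q\in NH^1(A,G)$ with $\kappa(Q)=\nu_*y$. Its reduction to $A_0[t]$ has
zero characteristic classes, so this reduction is trivial by Step 1.
Hence $P=Q|_{t=1}$ belongs to $H^1(A,A_+;G)$, and $\kappa(P)=y$. \qed

\subsection{\emph{Proof of Theorem \ref{isotropic}}}
We modify a torsor along a finite \'etale subscheme of $\PP^1$, a device
that goes back to \cite{FP}. We use \cite[Theorem 4.2]{CF}: for a
totally isotropic reductive group over any ring $A$, a torsor on
$\PP^1_A$ that is trivial at $\infty$ is trivial on $\AAA^1_A$.

Assume that the characteristic classes of $P\otimes_\k\bar\k$ vanish. By
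Theorem \ref{main} the torsor $Q=\nu_*P$ over $A[t]$ becomes trivial
over $\bar\k$. So it becomes trivial over a finite field extension
$\k'=\k[y]/(F)$, where $F$ is monic and $F(0)\ne0$. Pull $Q$ back along
$$
\PP^1_A\setminus\{F=0\}\to\AAA^1_A,\qquad t=F(0)/F(y).
$$
The resulting torsor is trivial at $y=\infty$ and equals $P$ at $y=0$.

The $F$-adic completion of $A[y]$ is a $\k'$-algebra by Hensel's lemma.
So our torsor is trivial over this completion with $F$ inverted. By
Beauville--Laszlo gluing it extends to $\PP^1_A$. The extension is
trivial on $\AAA^1_A$, and hence $P$ is trivial. The converse is clear.
\qed

\section{Examples}\label{examples}

Let $A$ be finitely generated over a field $\k=A_0$ of characteristic
$0$. By \cite[Theorem 1.2]{CHWW1}, the space $K_0(A,A_+)^{(1)}$ vanishes
if $A$ is normal, and for $d\ge2$
\begin{equation}\label{hodge}
K_0(A,A_+)^{(d)}=\Coker\bigl(H^{d-1}_{cdh}(A,\Omega^{d-2})\to
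H^{d-1}_{cdh}(A,\Omega^{d-1})\bigr).
\end{equation}
Here differential forms are taken over $\QQ$. For the cone over a smooth
variety the right hand side is computed in \cite[Theorem 2.1]{CHWW1},
and Theorem \ref{main} takes the following form.

\begin{corollary}\label{cones}
Let $A$ be the homogeneous coordinate ring of a smooth projective
variety $Y$ over $\k$, and let $G$ be split semisimple. Then
$$
H^1(A,A_+;G)\cong\bigoplus_{j=1}^r\ \bigoplus_{i\ge1}
H^{d_j-1}\bigl(Y,\Omega_{Y/\QQ}^{d_j-1}(i)\bigr).
$$
\end{corollary}

\begin{example}
Let $\k=\bar\QQ$, and let $Y\subset\PP^{n-1}$, $n\ge3$, be the smooth
hypersurface defined by a form $f$ of degree $e$. Let $J$ be the
Jacobian ring of $f$. For $p,i\ge1$ the group $H^p(Y,\Omega^p(i))$
vanishes unless $n=2p+2$. In that case Griffiths' residue calculus
identifies it with $J_{n(e-2)/2+i}$. Hence the principal $G$-bundles on
the cone $\{f=0\}\subset\AAA^n$, for $G$ semisimple, are classified by
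$$
\bigl(J_{>n(e-2)/2}\bigr)^{\oplus a},\qquad a=\#\{j:2d_j=n\}.
$$
For $e\ge3$ the cone carries nontrivial $E_8$-bundles exactly when
$n\in\{4,16,24,28,36,40,48,60\}$.
\end{example}

The next corollary extends Raghunathan's theorem from affine spaces to
toric and quotient singularities.

\begin{corollary}\label{serre}
Let $A$ be the $\k$-algebra of a normal affine monoid without nontrivial
units, or the ring of invariants of a finite group
$\Gamma\subset\GL_n(\k)$. Let $G$ be a totally isotropic reductive
$\k$-group. Then every $G$-torsor over $A$ that is trivial at the vertex
is trivial.
\end{corollary}

\begin{proof}
By Theorem \ref{isotropic} it suffices to show that $K_0(A)=\ZZ$ when
$\k=\bar\k$. For monoid algebras this follows from \cite{Gu1}.

For rings of invariants we use (\ref{hodge}). The $cdh$-cohomology of
$\Omega^p_{/\k}$ agrees with its $h$-cohomology \cite{HJ}. Hence on
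$\AAA^n/\Gamma$ it is the $\Gamma$-invariant part of the cohomology on
$\AAA^n$, and it vanishes in positive degrees. The same holds for
$\Omega^p$, which is filtered with quotients
$\Omega^a_{\k/\QQ}\otimes_\k\Omega^{p-a}_{/\k}$.
\end{proof}

Finally, Theorem \ref{main} gives cancellation theorems that involve no
bound on the dimension.

\begin{corollary}\label{cancel}
Let $H\to G$ be a homomorphism of split reductive groups such that
$\Inv(G)\to\Inv(H)$ is onto. Then $H^1(A,A_+;H)\to H^1(A,A_+;G)$ is
injective for every graded $\QQ$-algebra $A$.
\end{corollary}

\begin{proof}
The characteristic classes of an $H$-torsor are among those of the
induced $G$-torsor.
\end{proof}

This applies to $\SO_{2n+1}\subset\GL_{2n+1}$, to $F_4\subset E_6$, and
to $G_2\subset\GL_8$. Thus an octonion algebra on a complex cone is
determined by its underlying module. Over general rings it is not even
determined by its norm form \cite{Gi}.

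\end{document}
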